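# Ax's theorem with all exponential sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** An exponential sum over $\mathbb F_q$ has a canonical expansion in powers of $\sqrt q$ with bounded coefficients. We add all these coefficients to the language of finite fields, in continuous logic, and allow quantifiers over multiplicative characters. The resulting theory is decidable, eliminates quantifiers, is simple, and defines no new subsets of affine space. This extends Hrushovski's theorem on additive characters, in every characteristic, and answers his question on the next-to-leading-order counting measure.

In analytic terms, any function built from bounded normalized exponential sums by suprema, averages and polynomial operations can be approximated, uniformly and effectively for large $q$, by one such sum.

## 1. Introduction

Ax [Ax] proved that the theory of finite fields is decidable. Kiefe [Ki] gave an explicit quantifier elimination. Chatzidakis, van den Dries and Macintyre [CDM] showed that the leading term $\mu_0q^d$ of the size of a definable set varies definably, and Kowalski [Ko] estimated exponential sums over such sets.

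Hrushovski [H1] used continuous logic to make an additive character part of the structure. For the characteristic zero limit $\mathsf{PF}_+$ he proved decidability, quantifier elimination, definability of the measure and simplicity, and showed that no new sets become definable. Ludwig [L] obtained quantifier elimination, a definable measure and simplicity after adding a generic multiplicative character.

These theories record only the leading term of a sum. A Kloosterman sum divided by $q$ is zero in the limit, and the same sum divided by $\sqrt q$ is not part of the structure. Hrushovski asks whether even the second term in the count of a definable set can be added without losing tameness [H1, §6.5]. We show that all terms of all sums can be added at once.

Let $\mathcal C$ be the class of structures $k=(\mathbb F_q,\widehat{\mathbb F_q^*},\psi)$. The second sort is the group of multiplicative characters, and $\psi$ is any nontrivial additive character. We put $\chi(0)=0$ for every $\chi$. For $f,g_1,\dots,g_s\in\mathbb Z[x,y]$ let
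$$S(y,\chi_1,\dots,\chi_s)=\sum_{x\in\mathbb F_q^n}\psi(f(x,y))\prod_{l=1}^s\chi_l(g_l(x,y)).\tag{1}$$
Grouping the Frobenius eigenvalues of $S$ by absolute value gives an expansion
$$S=\sum_{w=0}^{2n}S^{[w]}q^{w/2},$$
in which each $S^{[w]}$ is bounded independently of $k$ and the arguments. Our language consists of the ring operations, the group operations on characters, and a *basic predicate* for each $S^{[w]}$. Let $T$ be the asymptotic theory of $\mathcal C$ as $q\to\infty$.

**Theorem 1.1.**

1. *$T$ is decidable, and is axiomatized as in Proposition 3.9. Its restriction to any characteristic, zero or positive, is decidable. So is the theory of $\mathcal C$ itself.*
2. *$T$ eliminates quantifiers: every formula is a uniform limit of linear combinations of basic predicates.*
3. *Integration against the pseudo-finite measure is definable. On an absolutely irreducible variety, a tuple of basic predicates is distributed as a linear image of Haar measure on a coset of a compact Lie group.*
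4. *$T$ is simple, and both sorts have SU-rank $1$.*
5. *If $F$ is the field sort of a model, every definable subset of $F^n$ is definable, with parameters, in the language of rings.*
6. *The completions of $T$ are determined by the basic predicates without variables. The possible values of these are exactly the pointwise limits of their values in members of $\mathcal C$.*

For a ring-definable set $D$ of dimension $d$ and measure $\mu_0$, let $\mu_1(D)$ be the limit of $q^{1/2-d}(|D|-\mu_0q^d)$. The next statement answers Hrushovski's question affirmatively.

**Corollary 1.2.** *Let $F$ be an infinite ultraproduct of finite fields, expanded by $\mu_1$ on all ring-definable families. Then $\mathrm{Th}(F,\mu_1)$ is simple, and every definable subset of $F^n$ is definable in the pure field.*

The case $n=s=0$ of (1) gives $\psi$, so $\mathsf{PF}_+$ is a reduct of the characteristic zero part of $T$. After naming a character, so is Ludwig's theory. The language also contains normalized Gauss, Jacobi and Kloosterman sums, and the Frobenius traces of families of smooth projective varieties.

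Decidability needs no case of the Sato–Tate or Tate conjectures. The reason is that $\mathcal C$ contains all extensions of $\mathbb F_p$, so we see all powers of each Frobenius element.

Two statements of [H1] are not extended here. We obtain the independence theorem over models, by simplicity, but not higher amalgamation. Also, we do not know whether prime fields alone have the full characteristic zero theory; Corollary 5.5 reduces this to a question about point counts.

**Continuous logic.** We follow the conventions of [H1, §1]; see also [BBHU], and [BY] for simplicity. Equality is discrete and formulas have bounded complex values. Connectives are conjugation and polynomials over $\mathbb Q(i)$. Quantifiers are suprema of real formulas, and uniform limits are allowed. A set is *definable* if its characteristic function is a formula with parameters. Decidability means that the set of possible values of a sentence can be computed to any precision. Every model of $T$ embeds elementarily in a highly saturated ultraproduct of members of $\mathcal C$, so we work in such ultraproducts.

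**Earlier work.** Our main inputs are the equidistribution theory of Deligne [D] and its multiplicative analogue due to Katz [K2], since generalized in [FFK]. Proposition 3.3 is an effective variant of the stratification theorems of [KL] and [FK]; see [BKW] for a survey. Its translation argument is familiar from ramification theory. Proposition 3.4 uses Deligne's affine weak Lefschetz theorem, in the manner of [K1]. The deduction of simplicity from a measure follows [CDM] and [H2].

Section 5 combines a lemma of Faltings [Fa] with the idea behind Serre's Frobenius tori, which Zywina [Z] also uses for computation. Exponential sums in pseudo-finite fields were studied earlier by Tomašić [To]. Johnson [J] proved the definability of counting modulo $n$.

## 2. Unbounded sums

A *sum* is a finite linear combination, over $\mathbb Q(i)$, of expressions $q^{w/2}S$ with $w\in\mathbb Z$ and $S$ as in (1). It is *bounded* if it is bounded over all $k\in\mathcal C$ and all arguments. Every bounded sum will be a formula of $T$. One might try to admit the other sums by truncating them, but this fails.

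**Proposition 2.1.** *Add a predicate $\min(1,\max(0,\phi))$ for every real-valued sum $\phi$. The resulting asymptotic theory is undecidable and has the strict order property.*

*Proof.* Let $a(y)=q-|\{(u,v):v^2=u^3+y_1u+y_2\}|$. This is an integer-valued sum, and so is any integer polynomial in copies of it (Lemma 3.2). By Deuring's theorem, over $\mathbb F_p$ with $p\ge5$ it takes every integer value of modulus less than $2\sqrt p$.

For an integer polynomial $P$, consider $\inf\min(1,P(a(y^1),\dots,a(y^n))^2)$. If $P$ has no integer zero, this equals $1$ in every finite field. Otherwise it equals $0$ in all large prime fields. Matiyasevich's theorem gives undecidability. Truncating $a(y)-a(y')$ defines a partial order with arbitrarily long chains. ∎

## 3. The theory of pseudo-finite fields with exponential sums

### The language

Let $k_r$ be the degree $r$ extension of $k$, with additive character $\psi\circ\mathrm{Tr}$. An argument $z=(y,\chi)$ in $k$ is viewed in $k_r$ by composing its characters with the norm. Sheaves have coefficients in $\overline{\mathbb Q}_\ell\cong\mathbb C$, where $\ell$ is prime to $q$. The summand in (1) is the trace function of
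$$\mathcal L=\mathcal L_\psi(f)\otimes\bigotimes_l\mathcal L_{\chi_l}(g_l)\qquad\text{on}\qquad V=\Big\{\prod_l g_l\ne0\Big\}.$$
Let $\pi$ be the projection of $V$ to the $y$-coordinates.

**Fact 3.1** ([D, 3.3], [K1]). *On an affine variety where the $g_l$ are invertible, the total dimension of $H_c^*(\mathcal L)$ is bounded by an explicit function of the number of variables and the number and degrees of the polynomials involved. The Frobenius eigenvalues have absolute values $q^{w/2}$, with integer weights $w$ between $0$ and twice the dimension.*

By the trace formula, any sum has a unique expression $\phi(k_r,z)=\sum_\alpha m_\alpha\alpha^r$, valid for all $r\ge1$. We call the $\alpha$ with $m_\alpha\ne0$ its *eigenvalues* at $(k,z)$. A bound $B$ for their number, their weights and $\sum|m_\alpha|$ can be computed from $\phi$. Define
$$\phi^{[w]}(k,z)=q^{-w/2}\sum_{|\alpha|=q^{w/2}}m_\alpha\alpha .$$
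This is a linear combination of basic predicates. It can be computed in any given $k$ from the values on $k_1,\dots,k_{2B}$.

If $\phi$ is bounded, letting $r\to\infty$ shows that its weights are at most $0$. Hence
$$|\phi|\le B,\qquad|\phi-\phi^{[0]}|\le Bq^{-1/2}.\tag{2}$$
Unless they concern $r\to\infty$, all $O$-constants below are uniform in $k$ and $z$, and are computable from the data.

**Lemma 3.2.** *Sums are effectively closed under products, conjugation, substitution of terms, and summation over a variable of either sort. They include the characteristic functions of constructible sets over $\mathbb Z$. If $\phi$ is a sum, so is $(k,z)\mapsto\phi(k_r,z)$ for each fixed $r$.*

*Proof.* For products, use disjoint summation variables. The remaining assertions, except the last, follow from
$$1_{P=0}=q^{-1}\sum_t\psi(tP),\qquad\bar\chi(g)=\sum_u1_{ug=1}\chi(u),\qquad\sum_\chi\chi(g)=(q-1)1_{g=1}.$$

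For the last, write $\exp\sum_r S(k_r)X^r/r=\sum_r H_rX^r$. By the Euler product, $H_r$ is the sum of $\psi(\sum_if(x^i,y))\prod_l\chi_l(\prod_ig_l(x^i,y))$ over Frobenius-stable multisets $\{x^1,\dots,x^r\}\subset\overline{\mathbb F}_q^{\,n}$. Code such a multiset by the coefficients of
$$\prod_i\Big(X_0+\sum_jX_jx^i_j+X'f(x^i,y)+\sum_lX_l''g_l(x^i,y)\Big).$$
The codes form a constructible set, whose rational points are the stable multisets. The arguments of $\psi$ and the $\chi_l$ are among the coefficients. So $H_r$ is a sum, and $S(k_r)$ is a polynomial in $H_1,\dots,H_r$. ∎

### Ramification

In characteristic $p$, call $c\in\mathbb F_q^*$ *special* if $\psi(c(u^p-u))=1$ for all $u$. There are $p-1$ special elements. Given an integer $N$, call $c$ *admissible* if $p\mid N$ and $c$ is special, or $p\nmid N$ and $c=1$. The uniform probability distribution on admissible elements is a sum:
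$$\delta(c)=1_{N\ne0}1_{c=1}+\sum_{p\mid N}\frac{1_{p=0}1_{c\ne0}}{p-1}\;q^{-1}\sum_u\psi(c(u^p-u)).$$

**Proposition 3.3.** *Given finitely many sums (1), one can compute integers $N,h$ and a finite partition of the $(y,c)$-space over $\mathbb Z$ into locally closed strata, such that the following hold for all $k$, all characters, and all admissible $c$.*

(a) *Each $R^i\pi_!\mathcal L$ is lisse on the slice at $c$ of each stratum.*

(b) *Fix $y$. Suppose $\prod_l\chi_l^{n_l}\ne1$ whenever $n_1\neq0$ and all $|n_l|\le h$. Then the trivial character does not occur in the local monodromy at $0$ or $\infty$ of any $R^ig_{1!}(\mathcal L|V_y)$.*

*Proof.* We consider more general families $V\to Y$, with a function $f$ and units $g_l$ on $V$. Call a family *prepared* if $Y$ is regular, $V$ is the complement of a relative strict normal crossings divisor in a smooth projective $\bar V\to Y$, the function $g_1$ extends to a morphism $\bar g_1:\bar V\to\mathbb P^1$, and one of the following holds:

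- $f$ extends to a morphism $\bar V\to\mathbb P^1$ whose pole orders are invertible on $Y$;
- $Y$ has characteristic $p$, and $f=c(u^p-u)$ for a function $u$ on $V$.

*The prepared case.* In the second alternative, $\mathcal L_\psi(f)$ is trivial for special $c$. Near a boundary point choose relative étale coordinates $t_i$ in which the boundary is a union of coordinate hyperplanes. Each $g_l$ is a unit times a monomial. In the first alternative, at a pole of $f$, an étale change of one coordinate makes $f$ a monomial $t^{-a}$.

So, étale locally and up to a factor lisse on $\bar V$, the sheaf $\mathcal L$ is
$$\bigotimes_i\mathcal L_{\rho_i}(t_i)\quad\text{or}\quad\mathcal L_\psi(t^{-a})\otimes\bigotimes_i\mathcal L_{\rho_i}(t_i),\qquad\rho_i=\prod_l\chi_l^{\mathrm{ord}_{t_i}g_l}.$$
Let $h$ bound the absolute values of these orders. The extensions by zero of these models are constant families over $Y$, hence locally acyclic [SGA, Th. finitude, 2.16]. Properness gives (a).

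For (b), fix a geometric fibre. Extend $\mathcal L$ by zero to $\bar g_1^{-1}(\mathbb G_m)$, and then by derived direct image to $\bar V$. We claim that the stalk $\mathcal M$ at any point above $0$ or $\infty$ vanishes. We compute it at the origin of a local model.

In the first model some $t_i$ has $\mathrm{ord}_{t_i}g_1\ne0$, so $\rho_i\ne1$. Substitute $t_i\mapsto vt_i$, apply smooth base change, and restrict to the origin. This identifies the constant complex $\mathcal M$ on $\mathbb G_m$ with $\mathcal M\otimes\mathcal L_{\rho_i}(v)$.

In the second model choose $i$ with $a_i>0$ and substitute $t_i\mapsto t_i(1+vt^a)^{-1/a_i}$. This is defined on an étale neighbourhood of $\{0\}\times\mathbb A^1$. It preserves each boundary component and sends $t^{-a}$ to $t^{-a}+v$. So it identifies $\mathcal M$ with $\mathcal M\otimes\mathcal L_\psi(v)$ on $\mathbb A^1$.

In both cases $\mathcal M=0$. By proper base change, the inertia cohomology of $Rg_{1!}\mathcal L$ at $0$ and $\infty$ vanishes. Inertia has cohomological dimension one, so no $R^ig_{1!}\mathcal L$ has inertia invariants there. This is equivalent to (b).

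*The general case.* Properties (a) and (b) obey three rules.

- If they hold for two of $V$, an open subscheme, and its complement, they hold for the third.
- They descend from a finite flat surjective cover of $V$, since the trace map makes $\mathcal L$ a direct summand of the direct image.
- They descend along a finite surjective base change of $Y$.

Work over the generic point of an integral $Y$. After a finite base change, each top-dimensional component of $V$ has a dense open subset with a finite flat cover that is dense open in a prepared family. In characteristic zero this is Hironaka's theorem. In characteristic $p$, apply de Jong's theorem [dJ] to the cover $c(u^p-u)=f$.

All discarded subsets have smaller dimension. Induction on the fibre dimension, spreading out, and noetherian induction on $Y$ therefore give a finite derivation of (a) and (b) from the rules. Do this first over $\mathbb Q$, without the variable $c$, and spread out over some $\mathbb Z[1/N]$. Then do it over $\mathbb F_p$ for each $p\mid N$. A derivation can be certified by finitely many polynomial identities, so exhaustive search finds one. ∎

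### Extracting a weight

The predicates $S^{[w]}$ are not evidently closed under products or averages. Bounded sums are, and the next result lets us use them instead.

**Proposition 3.4.** *Given a sum $\phi$ and $w\in\mathbb Z$, one can compute a bounded sum $\theta$ with $\phi^{[w]}=\theta+O(q^{-1/2})$.*

*Proof.* Put $Q=q^{1/2}$. Say that a sum $E$ is *positive* at $(k,z)$ if all its multiplicities $m_\alpha$ there are nonnegative integers.

*Step 1: there is a sum $\theta_E$ with $E^{[w]}=\theta_E+O(1/Q)$ wherever $E$ is positive.* In this step we consider only such points. By Lemma 3.2 and Newton's identities, the elementary symmetric functions $e_j$ of the eigenvalues are given by sums.

Suppose the weights exceeding $w$ form the multiset $\omega$, with $r$ elements and total $|\omega|$. Put $u_{\omega,j}=Q^{-|\omega|-jw}e_{r+j}$. The terms of largest weight in $e_{r+j}$ use all $r$ of these eigenvalues. So
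$$u_{\omega,j}=\xi\,e_j(\alpha/Q^w:\ |\alpha|=Q^w)+O(1/Q),$$
where $|\xi|=1$ and $\xi$ is independent of $j$. In particular $E^{[w]}=\bar u_{\omega,0}u_{\omega,1}+O(1/Q)$. Moreover
$$v_{\omega,i}=|u_{\omega,i}|^2\prod_{i<j\le B}(1-|u_{\omega,j}|^2)$$
is $1+O(1/Q)$ if exactly $i$ eigenvalues have weight $w$, and is $O(1/Q)$ otherwise. Each application of $v\mapsto3v^2-2v^3$ squares the order of this error.

We claim that for every $A$ there is a sum $I_\omega$ equal, up to $O(Q^{-A})$, to the indicator of the condition that the weights exceeding $w$ form $\omega$. Use descending induction on $w$, starting with the constant $1$. Improve $v_{\omega,i}$ to precision $Q^{-A}$. The resulting sum is $O(Q^{A'})$ everywhere, for some $A'\ge0$. Multiply it by an $I_\omega$ of precision $Q^{-A-A'}$. This gives the indicator for $\omega$ with $i$ copies of $w$ adjoined, and proves the claim.

For $A$ sufficiently large we may take $\theta_E=\sum_\omega I_\omega\bar u_{\omega,0}u_{\omega,1}$.

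*Step 2: reduction to positive sums.* It suffices to treat $S$ as in (1). We use induction on $n$, the case $n=0$ being trivial. Let $S'(z,a)$ be the sum restricted to the hyperplane $x_n=a_0+a_1x_1+\dots+a_{n-1}x_{n-1}$, and put
$$E=(-1)^n(S-qS').$$
Apply Proposition 3.3 to $S'$. Fix $k,z$ and an admissible $c$, and call $a$ *general* if it lies in the stratum that is dense in the $a$-space. We show that $E$ is positive at every general $a$.

The map $(t,x)\mapsto(t,tx)$ is an affine open immersion of $\mathbb G_m\times V_y$ in $\mathbb A^{n+1}$. The extension by zero of $\mathcal L[n+1]$ along it is perverse [BBD, 4.1.3], and so is its Fourier transform [KL]. On a dense open set the transform is therefore one lisse sheaf $\mathcal F$, in degree $-n-1$. The trace of $\mathcal F$ at $b$ is
$$(-1)^{n+1}\sum_{t\ne0}\sum_x\psi(f)\prod_l\chi_l(g_l)\;\psi\Big(t\big(b_0+\sum_j b_jx_j\big)\Big)=E(z,a),$$
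where $a_j=-b_j/b_n$.

On the open set $\Omega$ where $b_n\ne0$ and $a$ is general, $E$ is also the trace function of a difference $\mathcal F_1-\mathcal F_2$ of lisse sheaves. By Chebotarev's theorem, $\mathcal F_1$ and $\mathcal F_2\oplus\mathcal F$ have the same semisimplification on a dense open subset of $\Omega$. Its fundamental group surjects onto that of $\Omega$. So $\mathcal F_2^{ss}$ is a summand of $\mathcal F_1^{ss}$ on all of $\Omega$, which proves positivity.

Now $S^{[w]}=(-1)^nE^{[w]}+S'^{[w-2]}$. Induction gives a sum $\theta'$ approximating the last term. Being general is a constructible condition, satisfied by $q^n+O(q^{n-1})$ values of $a$. Hence
$$\theta=q^{-n}\sum_c\delta(c)\sum_{a\text{ general}}\big((-1)^n\theta_E+\theta'\big)$$
equals $S^{[w]}+O(q^{-1/2})$. In particular it is bounded. ∎

### Compact groups

For character variables we need the following results of Katz.

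**Fact 3.5** ([K2, Chapters 2–5]). *Let $\mathcal N$ be a semisimple perverse sheaf on $\mathbb G_m/\mathbb F_q$, pure of weight $0$, with no geometric constituent a shifted Kummer sheaf. Let $R$ be its Euler characteristic. There is a reductive group $G\subset GL_R$ whose irreducible representations $\Lambda$ correspond to simple perverse sheaves $\mathcal N_\Lambda$ of the same kind, of Euler characteristic $\dim\Lambda$. The summands of the standard representation correspond to those of $\mathcal N$.*

*Let $v$ be a character of $\mathbb F_{q^r}^*$ such that $\mathcal N\otimes\mathcal L_v$ has no inertia invariants at $0,\infty$. It defines a conjugacy class $\mathrm{Fr}_v$ in $G$, with eigenvalues of modulus $1$, and*
$$\mathrm{tr}\,\Lambda(\mathrm{Fr}_v)=\sum_{t\in\mathbb F_{q^r}^*}v(t)\,\mathrm{tr}(\mathrm{Fr}_t\mid\mathcal N_\Lambda).$$
*For arbitrary $v$, the right side has modulus at most $\dim\Lambda$.*

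Let $\phi(v,z)$ be a tuple of bounded sums, and apply Proposition 3.3 to it. Fix $k$, $z=(y,\chi)$ and an admissible $c$. We consider two situations.

**(A)** $v$ is a tuple of field variables. We are given a smooth geometrically connected variety $U$ of dimension $d$, contained in the fibre over $(y,c)$ of one stratum. Put $\Theta_r=U(\mathbb F_{q^r})$.

**(B)** $v$ is one character variable and $d=1$. Call $v$ *exceptional* if $v^{n_0}\prod_l\chi_l^{n_l}=1$ for some $0<n_0\le h$ and $|n_l|\le h$. Let $\Theta_r$ be the set of nonexceptional characters of $k_r$. It omits boundedly many characters.

**Proposition 3.6.** *Suppose $\Theta_1\neq\emptyset$. There are a compact group $K$ of unitary $R\times R$ matrices, a unitary $\gamma$ normalizing $K$, and a linear map $\Phi$ on matrices with the following properties. The numbers $R$ and $\|\Phi\|$ have bounds computable from $\phi$. For $v\in\Theta_1$ we have $\phi^{[0]}(v,z)\in\Phi(K\gamma)$. For every polynomial $P$ in the coordinates and their conjugates,*
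$$q^{-d}\sum_{v\in\Theta_1}P(\phi(v,z))=\int_{K\gamma}P\circ\Phi+O(q^{-1/2}).$$
*The integral is for the Haar probability measure. The constant depends only on $\phi$, $P$ and, in case (A), a constructible family containing $U$.*

*Proof.* We first find a reductive $G\subset GL_R$ and classes $\mathrm{Fr}_v$, for $v\in\Theta_r$, with eigenvalues of modulus $1$, such that $\phi^{[0]}(v,z)=\Phi(\mathrm{Fr}_v)$. Here $\Phi$ is a combination of the traces on the summands of the standard representation. We also show that each irreducible representation $\Lambda$ of $G$ satisfies one of:

(i) $\Lambda$ is one-dimensional, and there is $\alpha$ with $\Lambda(\mathrm{Fr}_v)=\alpha^r$ for all $r$ and $v\in\Theta_r$;

(ii) the mean of $\mathrm{tr}\,\Lambda(\mathrm{Fr}_v)$ over $\Theta_r$ tends to $0$.

In case (A), twist the sheaves $R^i\pi_!\mathcal L$ by the powers of $q^{1/2}$ occurring in $\phi$. They are lisse on $U$, and their simple constituents are pure [D, 3.4.1]. Let $G$ be the arithmetic monodromy group of the direct sum of the constituents of weight $0$. An irreducible $\Lambda$ with geometric invariants is geometrically trivial, and satisfies (i). Otherwise $H_c^{2d}(U,\Lambda)=0$, and Deligne's bound gives (ii).

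In case (B), each sum (1) is the Mellin transform of a mixed complex on $\mathbb G_m$. This complex is the direct image with compact supports, under the argument of $v$, of the remaining factors of $\mathcal L$. Twist as before, and let $\mathcal M$ be a simple perverse constituent. It is pure [BBD, 5.3.4].

By Proposition 3.3(b), for nonexceptional $v$ the ordinary and compactly supported cohomology of $\mathcal M\otimes\mathcal L_v$ agree. So this cohomology lies in degree $0$ and is pure of the weight of $\mathcal M$. It vanishes if $\mathcal M$ is of Kummer type. Apply Fact 3.5 to the direct sum of the other constituents of weight $0$.

By orthogonality of characters, the mean in (ii) is the trace of $\mathcal N_\Lambda$ at the point $1$ over $k_r$, up to $O(q^{-r})$. If $\mathcal N_\Lambda$ is supported at $1$, then (i) holds. Otherwise its stalk at $1$ has weights at most $-1$, and (ii) holds.

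In both cases $R$ is at most the total dimension of the cohomology groups of the sums at a point of some $\Theta_r$. Fact 3.1 therefore bounds $R$ and $\|\Phi\|$.

Take a maximal compact subgroup $\tilde K$ of $G$, which we may assume unitary. Let $\gamma_v\in\tilde K$ be conjugate to the semisimple part of $\mathrm{Fr}_v$. The representations satisfying (i) form a group of characters; let $K$ be their common kernel in $\tilde K$. In case (A), $K$ is a maximal compact subgroup of the geometric monodromy group. Put $\gamma=\gamma_v$ for some $v\in\Theta_1$. Then $\gamma_v\in K\gamma^r$ for all $v\in\Theta_r$.

The integral of $\mathrm{tr}\,\Lambda$ over $K\gamma^r$ is $\alpha^r$ in case (i). It is $0$ otherwise, since $\Lambda$ then has no $K$-invariants. Expand $P\circ\Phi$ in irreducible characters of $\tilde K$. We find that $J_r=\int_{K\gamma^r}P\circ\Phi$ is a linear combination of $r$-th powers of numbers of modulus $1$. We also find that the mean of $P(\phi)$ over $\Theta_r$ is $J_r+o(1)$.

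It remains to make the error uniform. We may take $P$ to be a monomial. Then $A=q^{-d}\sum_vP(\phi)$ is itself a sum, where $v$ ranges over $U$ in case (A) and over all characters in case (B). Since $A(k_r)-J_r\to0$, the eigenvalues of $A$ at our parameter have weight at most $0$, and $A^{[0]}(k)=J_1$. Fact 3.1, applied to $A$, gives $A(k)=J_1+O(q^{-1/2})$. ∎

**Corollary 3.7.** *Let $\phi(v,z)$ be a bounded sum, with $v$ one variable of either sort. One can compute constants $R,C$ and, for each $j\geq1$, a bounded sum $M_j(z)\ge0$ such that*
$$(1+C)^{-1}M_j\le\sup_v|\phi|^{2j}\le(j+1)^{R^2}M_j+O_j(q^{-1/2}).$$

*Proof.* Restrict the polynomials of degree at most $j$ in the matrix entries to $K\gamma$. They form a $K$-invariant space of dimension at most $(j+1)^{R^2}$. For an orthonormal basis $(P_i)$, the function $\sum|P_i|^2$ is $K$-invariant, so it equals this dimension. Cauchy–Schwarz gives the Nikolskii inequality
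$$\sup_{K\gamma}|\Phi|^{2j}\le(j+1)^{R^2}\int_{K\gamma}|\Phi|^{2j}.$$

For a field variable, let $Z_c$ be the complement of the dense stratum in the $v$-line over $(y,c)$. It is finite of bounded size. Call $v$ *exceptional* if it lies in $Z_c$ for every admissible $c$. For nonexceptional $v$ of either sort, Proposition 3.6 and (2) give
$$|\phi(v,z)|^{2j}\le(j+1)^{R^2}q^{-1}\sum_{v'}|\phi(v',z)|^{2j}+O_j(q^{-1/2}).\tag{3}$$

According to the sort of $v$, put
$$\zeta(v,z)=\sum_c\delta(c)1_{Z_c}(v)\qquad\text{or}\qquad\zeta(v,z)=2q^{-1}\sum_{n}\sum_x\Big(v^{n_0}\prod_l\chi_l^{n_l}\Big)(x),$$
with $n$ ranging over the exponents in (B). This is a nonnegative sum, at least $1$ at exceptional $v$, and $\sum_v\zeta\le C$ for a computable $C$. Take $M_j=\sum_v(q^{-1}+\zeta)|\phi|^{2j}$. ∎

### Quantifier elimination

**Theorem 3.8.** *For every formula $\varphi(z)$ and $\epsilon>0$ there are a bounded sum $\theta$ and an integer $q_0$ such that $|\varphi-\theta|\le\epsilon$ whenever $q\ge q_0$. If $\varphi$ is built without limits, $\theta$ and $q_0$ can be computed.*

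*Proof.* Use induction on $\varphi$. Basic predicates are covered by Proposition 3.4. Field equality is a bounded sum, and $1_{\chi=1}=q^{-1}\sum_x\chi(x)+O(1/q)$. Bounded sums are closed under the connectives.

For a supremum, add a constant to make the formula nonnegative, and replace it by $|\phi|$ for a bounded sum $\phi$ close to it. Both $(1+C)^{1/2j}$ and $(j+1)^{R^2/2j}$ tend to $1$. So by Corollary 3.7, $M_j^{1/2j}$ is as close to $\sup_v|\phi|$ as we wish, once $j$ and then $q$ are large. Finally, approximate the $2j$-th root by a polynomial on the range of $M_j$. ∎

Together with (2), this proves Theorem 1.1(2).

### Completions and axioms

For a bounded sum $\theta$, write $[\theta]$ for the formula $\theta^{[0]}$.

**Proposition 3.9.** *Theorem 1.1(6) holds, and $T$ is axiomatized by the following statements about bounded sums.*

1. *The map $\theta\mapsto[\theta]$ is a homomorphism of $\mathbb Q(i)$-algebras respecting conjugation. Each atomic formula equals $[\theta]$ for the sum $\theta$ used for it in Theorem 3.8.*
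2. *In the notation of Corollary 3.7, $(1+C)^{-1}[M_j]\le\sup_v|[\phi]|^{2j}\le(j+1)^{R^2}[M_j]$.*
3. *If $\theta$ has no variables, then $|[\theta]|\le\sup_{k\in\mathcal C}|\theta^{[0]}(k)|$.*

*Proof.* By quantifier elimination, a completion is determined by the basic predicates without variables. Their values are limits of values in $\mathcal C$.

Conversely, given $k$, choose $r\to\infty$ so that $(\alpha/|\alpha|)^r\to\alpha/|\alpha|$ for each of the countably many eigenvalues of sums without variables. The corresponding ultraproduct of the $k_r$ gives these predicates the same values as $k$. Compactness proves (6). It also follows that the bound in axiom 3 is the maximum of $|[\theta]|$ over the completions of $T$.

The axioms hold in $T$. In any structure satisfying axioms 1 and 2, the proof of Theorem 3.8 approximates each sentence by the same $[\theta]$ as in $T$. By axiom 3, evaluation in this structure extends to a character of the algebra of continuous functions on the space of completions. Every such character is evaluation at a completion, so the structure is a model of $T$. ∎

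### Simplicity

Bounded sums are closed under $q^{-1}\sum_v$, for $v$ of either sort. By Theorem 3.8, the limiting average $\int\eta(v,z)\,dv$ of a formula is therefore a formula.

For a set $A$, let $\mathrm{cl}(A)$ consist of:

- the field elements algebraic over the field part of $A$ together with, in positive characteristic, the special elements;
- the characters with a positive power in the group generated by the characters in $A$.

This is a pregeometry, and $\mathrm{cl}(A)\subseteq\mathrm{acl}(A)$.

**Lemma 3.10.** *Let $\eta$ take values in $[0,1]$. If $\eta(a,b)=1$ and $a\notin\mathrm{cl}(b)$, then $\int\eta(v,b)\,dv>0$. In particular $\mathrm{cl}=\mathrm{acl}$.*

*Proof.* Choose a bounded sum $\phi$ within $1/10$ of $\eta$. The element $a$ is not exceptional for $\phi$. If the integral vanished, then $\int|[\phi]|^{2j}\le10^{-2j}$. Inequality (3) would give $(9/10)^{2j}\le(j+1)^{R^2}10^{-2j}$ for all $j$, which is false. The last assertion follows because finite sets have measure zero. ∎

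**Proposition 3.11.** *$T$ is simple, and both sorts have SU-rank $1$.*

*Proof.* Let $a\notin\mathrm{cl}(Ab)$ be one element, and suppose $\mathrm{tp}(a/Ab)$ divides over $A$. Then there are a $[0,1]$-valued formula $\eta$ over $A$ with $\eta(a,b)=1$, an $A$-indiscernible sequence $(b_i)$ beginning with $b$, and an integer $n$, such that no $v$ makes $n$ of the $\eta(v,b_i)$ positive. Hence $\sum_i\int\eta(v,b_i)\,dv\le n$. By Lemma 3.10 the terms are equal and positive, a contradiction.

Algebraic types over $A$ do not divide over $A$ either. By left transitivity of nondividing, the type of a finite tuple over $B$ does not divide over any $A\subseteq B$ over which the tuple has the same $\mathrm{cl}$-dimension. There is a finite such $A$, so $T$ is simple. A nonalgebraic $1$-type has only algebraic forking extensions, which gives the ranks. ∎

## 4. Definable integration, and comparison with the pure field

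**Proposition 4.1.** *Let $W_y$ be a constructible family of dimension at most $d$. For any formula $\varphi(x,z)$, the limit of $q^{-d}\sum_{x\in W_y}\varphi(x,z)$ is a formula in $z=(y,\chi)$.*

*Proof.* The operation takes bounded sums to bounded sums. It multiplies uniform errors by at most a constant, since $|W_y(\mathbb F_q)|=O(q^d)$. Apply Theorem 3.8. ∎

A definable set of dimension $d$ lies in a variety of dimension $d$, piecewise uniformly in families [CDM]. So the proposition includes integration over ring-definable sets.

**Proposition 4.2.** *Let $F$ be the field sort of an ultraproduct, $W$ an absolutely irreducible affine variety over $F$, and $\phi$ a tuple of bounded sums with parameters. There are a dense open $U\subseteq W$, a coset $K\gamma$ of a compact unitary group, and a linear map $\Phi$, such that $[\phi](U(F))=\Phi(K\gamma)$. The image of the pseudo-finite measure under $[\phi]$ is the image of Haar measure under $\Phi$.*

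*Proof.* Take $U$ smooth, affine and contained in one stratum. Proposition 3.6 gives $K_i,\gamma_i,\Phi_i$ in almost every factor. Pass to their ultralimits, using the Hausdorff metric for the $K_i$. The limit of the Haar measures is a $K$-invariant probability measure on $K$, hence is Haar measure.

The two image measures thus have the same moments, and are equal. Also $[\phi](U(F))\subseteq\Phi(K\gamma)$. The left side is closed by saturation, and the right side is the support of the measure, so they coincide. ∎

With Proposition 3.4, this proves Theorem 1.1(3). We turn to part (5).

**Proposition 4.3.** *Every definable subset $X$ of an affine variety $W(F)$ is ring-definable with parameters.*

*Proof.* It suffices to work in a saturated ultraproduct. We use induction on $\dim W$; finite sets are clear.

*Curves.* We may assume $W$ absolutely irreducible. Choose a real bounded sum $\phi$ within $1/10$ of $1_X$, and take $U$ from Proposition 4.2. In almost every factor, $\Phi_i(K_i\gamma_i)$ lies within $1/5$ of $\{0,1\}$. Work in such a factor and drop the index. There $X$ is represented by the condition $\mathrm{Re}\,\phi^{[0]}>1/2$.

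Choose $\epsilon>0$, independently of the factor, with $\epsilon\|\Phi\|<1/2$. Let $H\subseteq K$ be generated by the elements within $\epsilon$ of the identity. It is open in $K$ and normal in $\tilde K$. Distinct cosets are at distance at least $\epsilon$, so its index is at most some $n_0$ depending only on $R$ and $\epsilon$. The condition $\mathrm{Re}\,\Phi>1/2$ is constant on the $H$-cosets in $K\gamma$.

The group $K$ and the geometric monodromy group have the same component group. So $H$ determines an open subgroup $\Gamma$ of the geometric fundamental group of $U$, of index at most $n_0$ and normal in $\pi_1(U)$.

Membership of $x\in U(\mathbb F_q)$ in $X$ depends only on the conjugacy class of $\mathrm{Fr}_x$ modulo $\Gamma$. Indeed, the unipotent part of $\mathrm{Fr}_x$ lies in the identity component of the geometric monodromy group. Moreover, conjugation by $G$ on the finite set $K\gamma/H$ factors through $G/G^0=\tilde K/\tilde K^0$.

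Let $U_x\to U$ be the cover belonging to the subgroup $\Gamma\overline{\langle\mathrm{Fr}_x\rangle}$. It is geometrically connected, of degree at most $n_0$. A rational point lifts to a rational point of $U_x$ exactly when its Frobenius is conjugate to $\mathrm{Fr}_x$ modulo $\Gamma$. Thus $X\cap U$ is the union of the images of the rational points of at most $n_0$ such covers.

These covers have bounded genus. To see this, note that the Leray spectral sequence for $\pi$ over the affine curve $U$ degenerates. So Fact 3.1 bounds $\dim H^1_c(U,R^i\pi_!\mathcal L)$. The Euler–Poincaré formula then bounds the Swan conductors of these sheaves, and hence their ramification breaks. The breaks of the covers are no larger, and Riemann–Hurwitz bounds the genus.

Each cover has a rational point. By Riemann–Roch it can be presented, with its map to $U$, by polynomials of bounded number and degree. Łoś's theorem now shows that $X$ is ring-definable.

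*Dimension $d\ge2$.* Choose $W\to\mathbb A^{d-1}$ with fibres of dimension at most one, and a countable elementary submodel $M$ over which everything is defined. Each fibre $X_y$ is ring-definable. By saturation, one ring formula suffices for all $y$.

A pseudo-finite field eliminates imaginaries over an elementary submodel [H2]. So $X_y$ has a canonical parameter $b(y)$ in the field, and the graph of $b$ is a definable set. By Lemma 3.10, $b(y)$ is algebraic over the field $M(y)$. By saturation the graph lies in a variety of dimension at most $d-1$. It is ring-definable by induction, and hence so is $X$. ∎

*Proof of Corollary 1.2.* By [Ki], a ring formula is equivalent in large finite fields to a Boolean combination of formulas $\exists t\,P(t,x)=0$. The number of roots of $P$ is a sum, and is bounded unless $P$ vanishes identically in $t$. By interpolation, the characteristic function of a ring-definable set agrees with a sum for large $q$. So does the cardinality $|D_y|$ of a definable family.

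By [CDM], the parameters split into finitely many ring-definable sets on which $(d,\mu_0)$ is constant and $|D_y|-\mu_0q^d=O(q^{d-1/2})$. Hence $\mu_1(D_y)$ is the limit of a bounded sum, and $(F,\mu_1)$ is a reduct of a model of $T$. Apply Propositions 3.11 and 4.3. ∎

## 5. Decidability, and prime fields

It suffices to compute the supremum of a nonnegative sentence over each class in Theorem 1.1(1). Applying this to polynomial approximations of bump functions of a sentence then locates its set of values.

A *counting sum* is a sum $\tau(q)=\sum_\nu\lambda_\nu q^{w_\nu/2}|V_\nu(\mathbb F_q)|$, with $V_\nu$ of finite type over $\mathbb Z$.

**Lemma 5.1.** *Given a sentence $\sigma\ge0$ and $\epsilon>0$, one can compute a bounded counting sum $\tau$ and $q_0$ such that $|\tau(q)-\max_\psi\sigma|\le\epsilon$ for $q\ge q_0$.*

*Proof.* Approximate $\sigma$ by a bounded sum $\theta$. Having no variables, $\theta$ involves only sums $\sum_x\psi(f(x))$. Let $\theta_b$ be obtained by replacing each $f$ by $bf$. For $b\ne0$, this is the value of $\theta$ for the character $\psi(b\,\cdot)$.

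By Theorem 3.8, $\sup_{b\ne0}|\theta_b|$ is approximated by a bounded sum $\theta'$ without variables. The supremum is independent of $\psi$, so we may replace $\theta'$ by $\tau=q^{-1}\sum_{b\ne0}\theta'_b$. This is a counting sum, because $q^{-1}\sum_{b\ne0}\psi(bf)=1_{f=0}-q^{-1}$. ∎

Fix $\tau$, and for a prime $p$ put
$$\Sigma_p=\sup_r|\tau^{[0]}(p^r)|=\limsup_{r\to\infty}|\tau(p^r)|.$$
The equality follows from (2) and recurrence on a compact torus.

**Lemma 5.2.** *Let $\Phi$ be a linear form on $\mathbb C^R$, and let $\beta,\beta'$ have coordinates of modulus $1$. Suppose that every relation $\beta'^n=1$ with $n\in\mathbb Z^R\cap[-j,j]^R$ also holds for $\beta$. Let $m_j(\beta')$ be the mean over $r\geq1$ of $|\Phi(\beta'^r)|^{2j}$. Then*
$$\sup_r|\Phi(\beta^r)|^{2j}\le(j+1)^R\,m_j(\beta').$$

*Proof.* Write $\Phi(u)^j=\sum_{n\in[0,j]^R}a_nu^n$. Partition the exponents into classes $I$ according to the value of $\beta'^n$. Then $m_j(\beta')=\sum_I|\sum_{n\in I}a_n|^2$. By hypothesis $\beta^n$ is also constant on each class. Apply Cauchy–Schwarz. ∎

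For fixed $p$, the eigenvalues of $\tau$ are computable algebraic numbers. Let $\beta$ list those of weight $0$. Then $m_j(\beta)$ is computable, and the lemma with $\beta'=\beta$ computes $\Sigma_p$ to any precision. To control all primes at once we use Faltings' argument.

**Lemma 5.3.** *Given $D$, an even integer $N$ and a multiple $N'$ of $N$, one can compute a finite set $\Pi$ of primes not dividing $N'$ with the following property. Let $\rho_1,\rho_2$ be continuous representations of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ over $\mathbb Q_2$, unramified outside $N$, of total dimension at most $D$. If their Frobenius traces agree on $\Pi$, then their characters agree.*

*Proof.* By Hermite–Minkowski, one can list the Galois extensions of degree at most $2^{D^2}$ unramified outside $N$. By Chebotarev, one can find $\Pi$ whose Frobenius elements meet all conjugacy classes of all their Galois groups.

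Let $A$ be the $\mathbb Z_2$-span of the image of $\rho_1\oplus\rho_2$. It has rank at most $D^2$, so the map to $(A/2A)^*$ factors through a listed extension. The conjugates of the chosen Frobenius elements therefore span $A/2A$. By Nakayama's lemma they span $A$, and the difference of the traces vanishes on $A$. ∎

**Proposition 5.4.** *One can compute $N$ such that $\sup_{p\nmid N}\Sigma_p=\limsup_{p\to\infty}\Sigma_p$. This number is computable.*

*Proof.* By resolution of singularities and search, we may assume that the $V_\nu$ are smooth and projective over $\mathbb Z[1/N]$, with $N$ even. Their $2$-adic cohomology groups are unramified outside $N$. For $p\nmid N$, the Frobenius polynomials have integer coefficients and the eigenvalues are pure, by Deligne. The dimensions can be read from the zeta function at one such prime.

List the eigenvalues $\alpha_1,\dots,\alpha_R$ at $p$ in blocks, one for each cohomology group. Put $s=\sqrt p$ and $\beta_i=\alpha_is^{-w(i)}$, where $w(i)$ is the cohomological degree. Then $\tau^{[0]}(p^r)=\Phi(\beta^r)$. The linear form $\Phi$ is independent of $p$ and symmetric within each block.

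Fix $j$ and a multiple $N'$ of $N$. We shall compute a finite set $\Pi$ of primes not dividing $N'$ such that
$$\Sigma_p\le(j+1)^{R/2j}\max_{p'\in\Pi}\Sigma_{p'}\qquad\text{for all }p\nmid N.\tag{4}$$

For $I\subseteq\mathbb Z^R\cap[-j,j]^R$, regard $F_I=\prod_{n\in I}(\beta^n-1)$ as a Laurent polynomial in indeterminates $\alpha,s$. Let $W$ be the finite group generated by the permutations within blocks and by $s\mapsto-s$. The elementary symmetric functions of $\{F_I\circ g:g\in W\}$ are integral Laurent polynomials, symmetric in each block and even in $s$.

Since $s^2=p$ is the eigenvalue on $\mathbb Q_2(-1)$, each of these functions is the Frobenius trace of a difference of two representations unramified outside $N$. Their dimensions are computable. Choose $D$ large enough for all $I$, and take $\Pi$ from Lemma 5.3.

Given $p\nmid N$, let $I$ be the set of $n$ in the cube with $\beta^n\ne1$. Then $F_I\ne0$ at $p$, so one of the elementary symmetric functions is nonzero at $p$. By Lemma 5.3 it is nonzero at some $p'\in\Pi$. Hence $F_I\ne0$ at $p'$, for some ordering within blocks and some choice of square root of $p'$.

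We may assume that this root is positive. Otherwise apply an automorphism of $\overline{\mathbb Q}$ changing its sign; this only permutes each block of eigenvalues. Now every relation in the cube satisfied by the normalized eigenvalues $\beta'$ at $p'$ is satisfied by $\beta$. Lemma 5.2 gives (4).

The factor in (4) tends to $1$ as $j\to\infty$, so (4) computes the supremum. Since $N'$ is arbitrary, the supremum equals the upper limit. ∎

*Proof of Theorem 1.1(1).* Take $\tau$ as in Lemma 5.1. Up to $\epsilon$, the supremum of $\sigma$ is:

- $\Sigma_p$ over the models of characteristic $p$;
- $\limsup_p\Sigma_p$ over the models of characteristic zero;
- $\sup_p\Sigma_p$ over all models of $T$.

Proposition 5.4 computes the second number. Together with the finitely many $\Sigma_p$ for $p\mid N$, it computes the third.

For the class $\mathcal C$, enlarge $q_0$ so that the error in (2) for $\tau$ is at most $\epsilon$ when $q\ge q_0$. Then the supremum over $q\ge q_0$ is within $2\epsilon$ of $\sup_p\Sigma_p$. The finitely many smaller structures can be examined directly. ∎

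**Corollary 5.5.** *The members of $\mathcal C$ with $q$ prime have as asymptotic theory the characteristic zero part of $T$ if and only if*
$$\limsup_{p\to\infty}|\tau(p)|=\limsup_{p\to\infty}\Sigma_p$$
*for every bounded counting sum $\tau$. In that case their theory is decidable.*

*Proof.* The condition is necessary because $|\tau^{[0]}|$ is a sentence. It is sufficient by Lemma 5.1. ∎

## 6. Some remaining questions

**Prime fields.** The condition in Corollary 5.5 is a density form of the Sato–Tate problem for arbitrary varieties over $\mathbb Q$. No characters occur in it. We do not prove it. Nor do we address Hrushovski's conjecture on prime fields with their standard additive character [H1, §5], where $\psi$ cannot be varied.

**Higher amalgamation.** Does $T$ have $n$-amalgamation over models for $n\ge4$? For $\mathsf{PF}_+$, the proof extends a character from a subgroup. Here one would have to glue conjugacy classes in noncommutative groups.

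**Other algebraic groups.** The theory of [FFK] suggests allowing quantifiers over the characters of any commutative algebraic group. Our method would require a uniform description of the exceptional characters, in place of Proposition 3.3(b).
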